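\documentclass[runningheads]{llncs}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{times}
\usepackage{float}

\floatstyle{boxed}
\newfloat{protocol}{bt}{lop}
\floatname{protocol}{Protocol}

\newtheorem{fact}{Fact}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\kb}[1]{|#1\rangle\langle #1|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\mboth}{\mathsf{both}}
\newcommand{\mone}{\mathsf{one}}
\newcommand{\mcode}{\mathsf{code}}
\newcommand{\PAR}[1]{\vspace{2mm}\noindent\textbf{#1}}

\title{Optimal Quantum Oblivious Transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Optimal Quantum Oblivious Transfer}
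\institute{}

\begin{document}

\maketitle

\begin{abstract}
  We determine the best security that quantum communication can give
  to $1$-out-of-$2$ oblivious transfer against unbounded parties. The
  optimal cheating probability, previously known to lie between $2/3$
  and $3/4$, is exactly $3\sqrt2-7/2\approx 0.7426$. It is attained by
  a two-message protocol resembling quantum randomized response. No
  protocol with more messages does better: the cheating probabilities
  of the two parties always satisfy $(P_A+7/2)(P_B+7/2)\geq 18$.

\noindent
{\bf Keywords:} oblivious transfer, optimal bias, quantum
cryptography, randomized response technique, semidefinite programming,
trace inequalities
\end{abstract}

\section{Introduction}

For some tasks, such as key distribution, quantum communication gives
essentially perfect security without computational assumptions. For
others it only limits the damage that a cheater can do, and one wants
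to know the exact limit. Three basic tasks of the second kind are
\emph{strong coin flipping}, \emph{bit commitment} and \emph{oblivious
  transfer}.

The limit is known for the first two. It is $1/\sqrt2$ for strong coin
flipping~\cite{Kit03,CK09} and about $0.739$ for bit
commitment~\cite{CK11}. For oblivious transfer (OT), which is complete
for secure two-party computation~\cite{Kil88}, it has remained open.
Here Alice holds two bits $x_0,x_1$, and Bob learns one of them,
$x_c$. A cheating Alice tries to guess $c$, and a cheating Bob tries
to guess both bits. Let $P_A$ and $P_B$ be their optimal success
probabilities. Chailloux, Kerenidis and Sikora~\cite{CKS13} asked how
small $\max(P_A,P_B)$ can be, and gave a protocol with $P_A=P_B=3/4$.
The best lower bound has been $2/3$~\cite{CGS16,Ami21}.

We improve both bounds until they meet. The answer is
\[
\min\ \max(P_A,P_B)=3\sqrt2-\tfrac72=0.74264\ldots\enspace,
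\]
where the minimum is over all quantum protocols. More generally, for
each value of $P_B$ in $[5/8,5/6]$, the least possible $P_A$ is given
by $(P_A+7/2)(P_B+7/2)=18$. Unlike the known optimal protocols for the
other two tasks, ours attains the optimum exactly and needs no weak
coin flipping. It consists of one qubit from Bob and one short reply.

The protocol has a parallel in polling. Ambainis, Jakobsson and
Lipmaa~\cite{AJL03} showed how to \emph{enforce} the randomization in
a randomized response: the interviewer supplies a quantum state, and
the respondent must form her answer from it. Our Alice resembles the
respondent. She sometimes reveals both bits, sometimes reveals only
one, and sometimes gives a coded answer. A qubit supplied by Bob
decides which. Alice cannot use her favourite kind of answer too
often, because Bob keeps a second qubit entangled with the first. Bob
gains nothing by tampering with the qubit, because the probabilities
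are chosen to make him indifferent.

The protocol also tells us what lower bound to look for. Its cheating
probabilities lie on a hyperbola, which suggests applying Kitaev's
product argument~\cite{Kit03} after a shift by $7/2$. What remains is
an inequality about the final state of an honest execution. This
inequality is the main technical result of the paper.

\PAR{Outline.}
Section~\ref{sec:rr} recalls quantum randomized response, and
Section~\ref{sec:rel} discusses earlier work on quantum OT\@.
Section~\ref{sec:blocks} collects the tools that we use, and
Section~\ref{sec:def} defines security. Section~\ref{sec:main} gives
the protocol and the matching lower bound. Section~\ref{sec:ext}
treats two variants of the problem. The appendices prove the trace
inequality and the form of Kitaev's duality that we need.

\section{Short Review of Quantum Randomized Response}\label{sec:rr}

In Warner's technique~\cite{War65}, a respondent protects a sensitive
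bit by reporting it truthfully only with a prescribed probability. If
she tosses the coin herself, nothing makes her respect that
probability. The protocols of~\cite{AJL03} take the coin out of her
hands.

\PAR{Enforcing the Randomization.}
In the simplest quantum protocol of~\cite{AJL03}, the interviewer
sends one of two non-orthogonal qubit states. The respondent flips the
qubit or not, according to her bit, and returns it. The interviewer
then measures it. The noise is carried by his state, so she cannot
push the distribution of the result beyond the prescribed range.

\PAR{Restraining the Interviewer.}
This alone lets the interviewer learn her bit with certainty, by
sending a basis state. The full protocol of~\cite{AJL03} therefore
lets the respondent make a random choice about what she has received.
She gets two qubits, tests one, and answers with the other.

Our protocol has analogues of both ingredients: the party who asks supplies the state, and
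the party who answers randomizes its use. However, it has no such test,
but a measurement with three outcomes, under which all states that the
asking party could send obey the same bound.

\section{Related Cryptographic Work}\label{sec:rel}

Lo~\cite{Lo97} showed that perfect quantum OT is impossible.
Chailloux, Kerenidis and Sikora~\cite{CKS13} proved
$\max(P_A,P_B)\geq 0.5852$. Their $3/4$ protocol has the same pattern
as ours: Bob sends half of an entangled state, and Alice writes her
bits into its phases. Chailloux, Gutoski and Sikora~\cite{CGS16}
raised the lower bound to $2/3$. They showed that $2/3$ is tight for a
different notion of cheating, in which the receiver must still learn
one bit with certainty. Bansal and Sikora~\cite{BS25} record $2/3$ and
$3/4$ as the best bounds for the standard notion, and state that the
optimality of $2/3$ is open.

The closest work is that of Amiri et al.~\cite{Ami21}. They derive the
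bound $2/3$ directly, using the square-root measurement, and raise it
to about $0.749$ for protocols whose output states are pure and
symmetric. (Ours are mixed.) They also give a protocol with cheating
probabilities $3/4$ and about $0.729$, and mix it with a trivial
protocol to reach about $0.74$. These last figures are averages,
computed in an asymptotic limit, and refer to a different security
definition; see also~\cite{BS25}. Our lower bound shows that they
cannot be attained for a single transfer under the definition
of~\cite{CKS13}. We do take two things from~\cite{Ami21}. The four
states of our coded answer are theirs, up to an isometry, and so is
the idea of mixing these states with a trivial protocol.

Switching between protocols after a common first message is studied
in~\cite{BS25}. Letting a measurement on half of an entangled pair
decide the outcome, subject to a later check, goes back at least to
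the weak coin flipping of Spekkens and Rudolph~\cite{SR02}. There is
also recent work on protocols and product bounds for Rabin's
all-or-nothing variant of OT~\cite{And25,AON26}, which is a different
task from ours.

Our lower bound starts from Kitaev's method~\cite{Kit03,ABDR04}. It
was applied to OT in~\cite{CKS13}, but there it bounds the probability
of \emph{forcing} the other party's output, not of guessing it.
Shifted products are a simple case of the operator monotone functions
in the later framework of Kitaev and Mochon~\cite{Moc07}. The new
ingredient on this side is Theorem~\ref{thm:trace}.

\section{Building Blocks}\label{sec:blocks}

All spaces are finite-dimensional. For Hermitian operators, $S\leq T$
means that $T-S$ is positive semidefinite (PSD). We write
$\ip{S}{T}=\Tr(S^\dagger T)$, and $\|S\|$ for the corresponding
(Hilbert--Schmidt) norm. The trace norm is $\|S\|_1$, and
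$\{S,T\}=ST+TS$. We often use that $\ip{S}{T}\geq0$ when $S$ and $T$
are PSD.

\PAR{Square Roots.}
The square root is operator monotone: $0\leq S\leq T$ implies $\sqrt
S\leq\sqrt T$~\cite{Bha97}. For Hermitian $T_i$ and real $c_i$ with
$\sum c_i^2\leq1$, the Cauchy--Schwarz inequality gives $(\sum
c_iT_i)^2\leq\sum T_i^2$. Since $T\leq\sqrt{T^2}$, we obtain the
following.

\begin{fact}\label{fact:root}
  If the $T_i$ are Hermitian and the $c_i$ are real with $\sum
  c_i^2\leq1$, then $\sum c_iT_i\leq(\sum T_i^2)^{1/2}$.
\end{fact}

Lieb's theorem~\cite{Lie73} says that $\ip{\sqrt S}{\sqrt T}$ is
jointly concave in PSD operators $S,T$. It is also homogeneous of
degree one, and hence superadditive.

\begin{fact}\label{fact:lieb}
  For PSD $S_i,T_i$, we have $\ip{(\sum S_i)^{1/2}}{(\sum
    T_i)^{1/2}}\geq\sum\ip{\sqrt{S_i}}{\sqrt{T_i}}$.
\end{fact}

\PAR{Distinguishing Two States.}
We use the standard bounds of Helstrom and of Powers and
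St{\o}rmer~\cite{PS70}.

\begin{fact}\label{fact:hel}
  Let $\omega_0,\omega_1$ be PSD with total trace $1$, the trace of
  each being its prior probability. The best probability of telling
  them apart is $\frac12(1+\|\omega_0-\omega_1\|_1)$, and this is at
  least $1-\|\sqrt{\omega_0}\sqrt{\omega_1}\|_1$.
\end{fact}

\PAR{Measuring Two Bits.}
Let $\Pi_x$, $x=(x_0,x_1)\in\{0,1\}^2$, be orthogonal projectors that
sum to the identity on a space $\cK$. Put $X_c=\sum_x(-1)^{x_c}\Pi_x$.
For an operator $T$ on $\cK$, let
\[
T^{(0)}=X_0TX_0\enspace,\qquad T^{(1)}=X_1TX_1\enspace,\qquad
T'=X_0X_1TX_0X_1\enspace.
\]
These three maps are self-adjoint involutions for $\ip{\cdot}{\cdot}$,
and they preserve positivity. The orthogonal projection onto the
block-diagonal operators is
\[
\cE(T)=\sum_x\Pi_xT\Pi_x=\tfrac14\bigl(T+T^{(0)}+T^{(1)}+T'\bigr)\enspace.
\]

\section{Security Definitions}\label{sec:def}

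We use the definition of random OT from~\cite{CKS13}, in the usual
model of two-party quantum protocols~\cite{Kit03,ABDR04}.

Alice has a private register $\cA$, Bob has a private register $\cB$,
and there is a message register $\cM$. All three start in the state
$\ket0$. The protocol is a finite sequence of unitaries
$U_1,\dots,U_m$. Each acts either on $\cA\otimes\cM$ (a step of Alice)
or on $\cM\otimes\cB$ (a step of Bob). At the end, Alice measures
$\cA$ with orthogonal projectors $\Pi_x$ and outputs $x=(x_0,x_1)$.
Bob measures $\cB$ with orthogonal projectors $\Gamma_{c,y}$ and
outputs two bits $(c,y)$. Each measurement has one more outcome, which
means \emph{abort}.

Coins, intermediate measurements and early aborts are represented by
purification. A cheater has unlimited private space and controls $\cM$
between the steps of the honest party. He may also prepare its initial
contents and keep its final contents. This loses no generality, since
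an honest party can swap $\cM$ with a private register.

\PAR{Correctness:}
If both parties are honest, nobody aborts and $y=x_c$. Moreover,
$x_0,x_1,c$ are independent uniform bits, Alice's coins and
measurement results are independent of $c$, and Bob's are independent
of $x_{1-c}$.

\PAR{Privacy of Bob:}
$P_A$ is the supremum, over all strategies of Alice, of the
probability that the honest Bob does not abort and that she guesses
his $c$.

\PAR{Privacy of Alice:}
$P_B$ is the supremum, over all strategies of Bob, of the probability
that the honest Alice does not abort and that he guesses her pair
$(x_0,x_1)$.

\vspace{2mm}
The \emph{bias} of the protocol is $\max(P_A,P_B)-1/2$. Our lower
bounds use only the first sentence of the correctness requirement.

\section{Optimal Quantum Oblivious Transfer}\label{sec:main}

\PAR{OT Protocol.}
Fix $t\in[5/8,5/6]$, which will be Bob's cheating probability, and put
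\[
p=\tfrac83(1-t)\enspace,\qquad q=3\bigl(t-\tfrac12\bigr)\enspace,\qquad
r=\frac{q}{p+q}\enspace.
\]
Then $p,q\in(0,1]$ and $rp=(1-r)q$. The construction is given in
Protocol~\ref{prot:ot}.

\begin{protocol}[ht]
  \textsc{Precomputation step:} \vspace*{-0.2cm}
  \begin{enumerate}
  \item Alice chooses uniform bits $x_0,x_1,z$. Her output will be
    $(x_0,x_1)$.
  \item Bob prepares two qubits in the state $\sqrt
    r\ket{00}+\sqrt{1-r}\ket{11}$.
  \end{enumerate}
  \vspace*{-0.2cm} \textsc{Interactive step:} \vspace*{-0.2cm}
  \begin{enumerate}
  \item Bob keeps the first qubit and sends the second one to Alice.
  \item Alice measures it with the Kraus operators
    \begin{gather*}
      W_\mboth=\sqrt{1-p}\,\kb0\enspace,\qquad
      W_\mone=\sqrt{1-q}\,\kb1\enspace,\\
      W_\mcode=\sqrt p\,\kb0+\sqrt q\,\kb1\enspace.
    \end{gather*}
    She sends the name of the outcome, together with the following.
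    \begin{itemize}
    \item $\mboth$: the state $\ket{x_0}\ket{x_1}$.
    \item $\mone$: the state
      $(\ket{0}\ket{x_0}+(-1)^z\ket{1}\ket{x_1})/\sqrt2$.
    \item $\mcode$: the measured qubit, mapped into a qutrit by
      \[
      \ket0\mapsto\ket2\enspace,\qquad
      \ket1\mapsto\bigl((-1)^{x_0}\ket0+(-1)^{x_1}\ket1\bigr)/\sqrt2\enspace.
      \]
    \end{itemize}
  \item Bob reads the name and computes his output $(c,y)$.
    \begin{itemize}
    \item $\mboth$: he chooses a uniform $c$ and measures qubit $c$ of
      the reply to get $y$. He measures the other qubit in the
      Hadamard basis.
    \item $\mone$: he measures the qubit that he kept, and aborts if
      it is $0$. Otherwise he measures the reply in the computational
      basis to get $(c,y)$.
    \item $\mcode$: he measures the kept qubit and the qutrit with the
      POVM elements $\kb{\phi_{c,y}}$, where
      $\ket{\phi_{c,y}}=\frac12\ket0\ket2+\frac{(-1)^y}{\sqrt2}\ket1\ket c$.
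      He aborts on the remaining outcome.
    \end{itemize}
  \end{enumerate}
  \caption{A two-message quantum OT protocol}
  \label{prot:ot}
\end{protocol}

\begin{theorem}\label{thm:prot}
  Protocol~\ref{prot:ot} is correct, and has $P_B\leq t$ and $P_A\leq
  1-r/2$. These two bounds satisfy
  $(1-\frac r2+\frac72)(t+\frac72)=18$. In particular, both equal
  $3\sqrt2-7/2$ when $t=3\sqrt2-7/2$.
\end{theorem}

\begin{proof}
  \emph{Correctness.} We have
  \begin{equation}\label{eq:povm}
    \sum_y\kb{\phi_{c,y}}=\tfrac12\kb0\otimes\kb2+\kb1\otimes\kb c\enspace.
  \end{equation}
  The sum over $c$ is a projector, so Bob's POVM is well defined. In
  the case $\mboth$, correctness is clear. In the case $\mone$, the
  kept qubit is $\ket1$, and Bob obtains $(c,x_c)$ with a uniform $c$
  independent of $(x,z)$. In the case $\mcode$, the relation
  $rp=(1-r)q$ makes the two qubits maximally entangled after Alice's
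  measurement. Bob's final state is therefore
  \[
  \tfrac1{\sqrt2}\ket0\ket2+
  \tfrac12\ket1\bigl((-1)^{x_0}\ket0+(-1)^{x_1}\ket1\bigr)\enspace.
  \]
  Its inner product with $\ket{\phi_{c,y}}$ is $1/\sqrt2$ if $y=x_c$,
  and $0$ otherwise. In all three cases, $c$ is uniform given Alice's
  records, and Bob's records are independent of $x_{1-c}$.

  \emph{Malicious Alice.} Let $G_c$ be Bob's POVM element, on the kept
  qubit and the whole reply, for not aborting and outputting the index
  $c$. It is block-diagonal in the name. Its three blocks are
  $\frac12\one$, $\kb1\otimes\kb c\otimes\one$, and the
  operator~\eqref{eq:povm}. Hence $G_c\leq D\otimes\one$, where
  $D=\frac12\kb0+\kb1$ acts on the kept qubit. Let $\tau_c$ be Bob's
  unnormalized state on the event that Alice guesses $c$. Whatever she
  does, the marginal of $\tau_0+\tau_1$ on the kept qubit is
  $r\kb0+(1-r)\kb1$. Her success probability is
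  \[
  \sum_c\Tr(G_c\tau_c)\leq\Tr\bigl((D\otimes\one)(\tau_0+\tau_1)\bigr)
  =\tfrac r2+(1-r)\enspace.
  \]

  \emph{Malicious Bob.} We may assume that he prepares a pure state
  $\ket{e_0}\ket0+\ket{e_1}\ket1$ and sends the last qubit. Put
  $w_j=\langle e_j|e_j\rangle$, so that $w_0+w_1=1$. The outcome
  $\mboth$ contributes at most $(1-p)w_0$ to his success probability.
  In the case $\mone$, the reply averaged over $z$ is the classical
  pair $(c,x_c)$ for a uniform $c$. This outcome contributes at most
  $(1-q)w_1/2$.

  In the case $\mcode$, his unnormalized state given $x$ is
  $\ket{\chi_x}=\ket v+(-1)^{x_0}\ket{v_0}+(-1)^{x_1}\ket{v_1}$, where
  $\ket v=\sqrt p\,\ket{e_0}\ket2$ and
  $\ket{v_c}=\sqrt{q/2}\,\ket{e_1}\ket c$. The Cauchy--Schwarz
  inequality with weights $\frac4{10},\frac3{10},\frac3{10}$ gives,
  for every $x$,
  \[
  \kb{\chi_x}\leq\Lambda:=\tfrac{10}4\kb v+\tfrac{10}3\kb{v_0}
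  +\tfrac{10}3\kb{v_1}\enspace.
  \]
  Since $x$ is uniform, this outcome contributes at most
  $\frac14\Tr\Lambda=\frac58pw_0+\frac56qw_1$, whatever measurement he
  uses. The total is at most
  \[
  w_0\bigl(1-\tfrac38p\bigr)+w_1\bigl(\tfrac12+\tfrac13q\bigr)
  =w_0t+w_1t=t\enspace.
  \]

  Finally, put $u=1-r/2$. Then
  \[
  (u+\tfrac72)(t+\tfrac72)-18=9(u-\tfrac12)(t-\tfrac12)-8(1-u)(1-t)
  =\tfrac32(1-r)q-\tfrac32rp=0\enspace.
  \]
  \qed
\end{proof}

\PAR{Optimality.}
We now show that no protocol improves on this trade-off.

\begin{theorem}\label{thm:lower}
  Every correct quantum OT protocol satisfies
  \[
  \bigl(P_A+\tfrac72\bigr)\bigl(P_B+\tfrac72\bigr)\geq18\enspace.
  \]
  Consequently, the bounds of Theorem~\ref{thm:prot} are equalities,
  and the optimal bias of quantum OT is $3\sqrt2-4$.
\end{theorem}

The proof has two ingredients. The first is Kitaev's duality, with
guessing as the cheater's goal. We derive this form of it in
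Appendix~\ref{app:dual}.

\begin{lemma}\label{lem:dual}
  For every $\varepsilon>0$ there are PSD operators $Z_0,\dots,Z_m$ on
  $\cA$ such that:
  \begin{enumerate}
  \item $\bra0Z_0\ket0\leq P_B+\varepsilon$;
  \item $Z_{j-1}\otimes\one_\cM\geq
    U_j^\dagger(Z_j\otimes\one_\cM)U_j$ if $j$ is a step of Alice, and
    $Z_{j-1}=Z_j$ otherwise;
  \item $Z_m\geq\Pi_x$ for all four $x$.
  \end{enumerate}
  There are also PSD operators $\tilde Z_0,\dots,\tilde Z_m$ on $\cB$
  with the same properties for the steps of Bob, where $\bra0\tilde
  Z_0\ket0\leq P_A+\varepsilon$ and $\tilde
  Z_m\geq\Gamma_{c,0}+\Gamma_{c,1}$ for both $c$.
\end{lemma}

The second is the following trace inequality, stated in the notation
of Section~\ref{sec:blocks}. Its proof is in Appendix~\ref{app:trace}.

\begin{theorem}\label{thm:trace}
  Let $\sigma_0,\sigma_1$ be PSD operators on $\cK$ such that
  $\sigma_c$ commutes with $X_c$. Let $M\geq\sigma_0$ and
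  $M\geq\sigma_1$, and put $\Sigma=7\sigma_0+7\sigma_1+2M$. Then
  \[
  \bigl\|\cE(\sqrt\Sigma)\bigr\|^2\geq
  \tfrac{23}2\Tr(\sigma_0+\sigma_1)-7\Tr M\enspace.
  \]
\end{theorem}

\begin{proof}[Theorem~\ref{thm:lower}]
  Take the operators of Lemma~\ref{lem:dual}. Let $\ket{\Psi_j}$ be
  the state after $j$ steps of the honest execution, and put
  \[
  F_j=\bra{\Psi_j}\,(Z_j+\tfrac72\one)\otimes\one_\cM\otimes
  (\tilde Z_j+\tfrac72\one)\,\ket{\Psi_j}\enspace.
  \]
  At a step of Alice, the last factor is unchanged, is PSD, and
  commutes with $U_j$. Property~2 is unaffected by the shift, so
  $F_{j-1}\geq F_j$. The same holds at a step of Bob. Therefore
  \[
  (P_B+\varepsilon+\tfrac72)(P_A+\varepsilon+\tfrac72)\geq F_0\geq
  F_m\enspace,
  \]
  and it suffices to prove $F_m\geq18$.

  For an operator $T$ on $\cB$, let
  $\Phi(T)=\Tr_{\cM\cB}\bigl((\one\otimes T)\kb{\Psi_m}\bigr)$. The
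  map $\Phi$ preserves positivity. Put
  \[
  \sigma_c=\Phi(\Gamma_{c,0}+\Gamma_{c,1})\enspace,\qquad
  M=\Phi(\tilde Z_m)\enspace.
  \]
  Then $M\geq\sigma_c\geq0$. Bob does not abort, so
  $\sigma_0+\sigma_1=\Phi(\one)$, which has trace $1$. Alice does not
  abort, so $\Phi(\one)$ is supported on the range $\cK$ of
  $\sum_x\Pi_x$. So is $M$, which is at most a multiple of
  $\Phi(\one)$. Since $y=x_c$, the operator $\Phi(\Gamma_{c,y})$ is
  supported on the eigenspace $X_c=(-1)^y$. Thus $\sigma_c$ commutes
  with $X_c$, and Theorem~\ref{thm:trace} applies.

  Let $Z$ be the compression of $Z_m$ to $\cK$, and let
  $\rho=\sqrt\Sigma$. From $Z\geq\Pi_x$ we get the bound given by the
  square-root measurement:
  \[
  \Tr(Z\Sigma)=\sum_x\Tr(\Pi_x\rho Z\rho\Pi_x)\geq
  \sum_x\Tr(\Pi_x\rho\Pi_x\rho\Pi_x)=\|\cE(\rho)\|^2\enspace.
  \]
  Since $M+\frac72\Phi(\one)=\frac12\Sigma$, we conclude that
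  \begin{align*}
    F_m&=\Tr\bigl((Z+\tfrac72\one)(M+\tfrac72\Phi(\one))\bigr)
    =\tfrac12\Tr(Z\Sigma)+\tfrac72\Tr M+\tfrac{49}4\\
    &\geq\tfrac12\bigl(\tfrac{23}2-7\Tr M\bigr)+\tfrac72\Tr M+\tfrac{49}4
    =18\enspace.
  \end{align*}
  \qed
\end{proof}

\section{Other Variants of OT and Extensions}\label{sec:ext}

\PAR{Chosen Inputs.}
In the other standard version of OT, the bits $x_0,x_1$ and $c$ are
inputs, and cheating is measured for uniform inputs. The two versions
reduce to each other with no change in $P_A$ or
$P_B$~\cite[Propositions~9 and~10]{CKS13}. Theorems~\ref{thm:prot}
and~\ref{thm:lower} therefore hold for chosen inputs as well. The
reduction adds two classical messages to Protocol~\ref{prot:ot}.

\PAR{Guessing the Parity.}
One can ask less of a cheating Bob, and let him win if he guesses
$x_0\oplus x_1$~\cite{SCK14}. Let $P_\oplus$ be his optimal
probability of doing so without Alice aborting. This variant has a
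different optimum, with a much shorter proof.

\begin{theorem}\label{thm:parity}
  Every correct quantum OT protocol satisfies $P_A+P_\oplus\geq3/2$.
  The infimum of $\max(P_A,P_\oplus)$ over all protocols is $3/4$.
\end{theorem}

\begin{proof}
  Let the cheater follow the protocol up to the final measurement.
  Take $\sigma_0,\sigma_1$ as in the proof of Theorem~\ref{thm:lower},
  and put $\sigma=\sigma_0+\sigma_1$ and $\Delta=\sigma_0-\sigma_1$.
  By Fact~\ref{fact:hel}, $P_A\geq\frac12(1+\|\Delta\|_1)$.

  Let $\Pi_\pm$ project onto the eigenspaces of $X_0X_1$. A cheating
  Bob holds a purification of $\sigma$. His unnormalized states
  $\omega_\pm$ for the two parities therefore satisfy
  \[
  \|\sqrt{\omega_+}\sqrt{\omega_-}\|_1=\|\Pi_+\sigma\Pi_-\|_1
  =\tfrac14\|\sigma-\sigma'\|_1\enspace.
  \]
  The commutation relations give
  $\sigma-\sigma'=\Delta^{(0)}-\Delta^{(1)}$, so this is at most
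  $\frac12\|\Delta\|_1$. By Fact~\ref{fact:hel},
  $P_\oplus\geq1-\frac12\|\Delta\|_1$. Adding the two bounds proves
  the inequality.

  For the upper bound we mix protocols by weak coin flipping, as
  in~\cite{CGS16}. For every $\varepsilon>0$, there is a coin flipping
  protocol in which neither party can make the other declare him the
  winner with probability above $\frac12+\varepsilon$~\cite{Moc07}.
  Run it first. If Bob wins, Alice gives the reply $\mboth$ of
  Protocol~\ref{prot:ot}. If Alice wins, she gives the reply $\mone$,
  with no qubit to check. A cheater who loses the coin flip guesses
  correctly with probability at most $1/2$. Hence
  $P_A,P_\oplus\leq\frac34+\frac\varepsilon2$.\qed
\end{proof}

\PAR{Remaining Questions.}
Theorem~\ref{thm:lower} holds for all values of $P_B$, but we have
shown it to be tight only on $[5/8,5/6]$ and at the trivial points
$(P_A,P_B)=(1,\frac12)$ and $(\frac12,1)$. We do not determine the
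rest of the trade-off curve. We also do not treat protocols whose
honest execution may fail.

\appendix

\section{Proof of the Trace Inequality}\label{app:trace}

\subsection{A Linear Model for the Square Root}

Both sides of Theorem~\ref{thm:trace} are continuous in $M$, so we may
assume that $M$ is invertible. Put
\[
\alpha=\sqrt{\sigma_0}\enspace,\qquad\beta=\sqrt{\sigma_1}\enspace,\qquad
\mu=\sqrt M\enspace,\qquad\rho=\sqrt\Sigma\enspace.
\]
Suppose for a moment that $\sigma_0,\sigma_1$ are commuting projectors
and that $M$ projects onto the sum of their ranges. Then $\rho$ is $4$
on the intersection of the ranges, $3$ on the rest of their sum, and
$0$ elsewhere. In other words, $\rho=\alpha+\beta+2\mu$. Our plan is
to use this linear expression in general. It satisfies the desired
inequality with an explicit surplus, and we show that the surplus
covers the error.

Define
\begin{gather*}
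  a=\mu-\alpha\enspace,\qquad b=\mu-\beta\enspace,\qquad
  h=a+b\enspace,\\
  n=\alpha+\beta-\mu=\alpha-b=\beta-a\enspace,\\
  \lambda=\alpha+\beta+2\mu=4n+3h\enspace,\qquad
  \xi=\lambda-\rho\enspace.
\end{gather*}
By operator monotonicity, $a$ and $b$ are PSD. The operators $n$ and
$\xi$ are Hermitian, but need not be PSD. The commutation hypothesis
gives
\begin{equation}\label{eq:inv}
  \alpha^{(0)}=\alpha\enspace,\quad\alpha^{(1)}=\alpha'\enspace,\quad
  \beta^{(1)}=\beta\enspace,\quad\beta^{(0)}=\beta'\enspace.
\end{equation}
Hence
\begin{equation}\label{eq:mu}
  \mu^{(0)}=\alpha+a^{(0)}\enspace,\qquad
  \mu^{(1)}=\beta+b^{(1)}\enspace.
\end{equation}

For Hermitian $S,T$, write $(S,T)=\ip{S}{T'}$. This form is symmetric,
is nonnegative on PSD pairs, and satisfies $|(S,T)|\leq\|S\|\,\|T\|$.
The surplus will be a combination of five nonnegative numbers:
\begin{gather*}
  L=\ip a\alpha+\ip b\beta\enspace,\qquad J=\ip ab\enspace,\qquad
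  K=\ip a{a^{(0)}}+\ip b{b^{(1)}}\enspace,\\
  N=(a,\beta)+(b,\alpha)\enspace,\qquad Y=(a,a)+(b,b)\enspace.
\end{gather*}
Directly from the definitions,
\begin{equation}\label{eq:forms}
  \begin{gathered}
    (n,h)=N-Y\enspace,\qquad(h,h)=Y+2(a,b)\enspace,\\
    (\alpha,\beta)=(n,n)+(n,h)+(a,b)\enspace.
  \end{gathered}
\end{equation}
Expanding both sides, and using $\rho^2=7\alpha^2+7\beta^2+2\mu^2$,
one checks that
\begin{equation}\label{eq:sq}
  \lambda^2-\rho^2=\{a,b\}+3\{a,\alpha\}+3\{b,\beta\}\enspace.
\end{equation}

By Fact~\ref{fact:root}, $\rho\geq c_1\alpha+c_2\beta+c_3\mu$ whenever
$(c_1^2+c_2^2)/7+c_3^2/2\leq1$. The choices $(1,1,1)$ and
$(\frac74,\frac74,\frac12)$ give
\begin{equation}\label{eq:xi}
  \xi\leq\mu\enspace,\qquad\xi\leq\tfrac34h\enspace.
\end{equation}
The choices $(\frac73,0,\frac23)$, $(0,\frac73,\frac23)$ and
$(0,0,\frac43)$ give
\begin{equation}\label{eq:rho}
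  \rho\geq3\alpha+\tfrac23a\enspace,\qquad
  \rho\geq3\beta+\tfrac23b\enspace,\qquad\rho\geq\tfrac43\mu\enspace.
\end{equation}

\subsection{Reduction to Four Lemmas}

\begin{proof}[Theorem~\ref{thm:trace}]
  Put $\gamma=\cE(\lambda)$ and
  $R=\frac{23}2(\|\alpha\|^2+\|\beta\|^2)-7\|\mu\|^2$. We must show
  that $\|\cE(\rho)\|^2\geq R$. The first lemma computes the surplus,
  and the other three bound the error.

  \begin{lemma}\label{lem:model}
    We have
    \begin{gather*}
      2\gamma=\tfrac12\lambda+\tfrac32(\alpha+\beta)+\tfrac23\lambda'
      +\tfrac13n'+a^{(0)}+b^{(1)}\enspace,\\
      \|\gamma\|^2=R+12L+8J+3N+\tfrac12Y+K\enspace.
    \end{gather*}
  \end{lemma}

  \begin{lemma}\label{lem:four}
    The following hold:
    \begin{enumerate}
    \item[\textup{(a)}] $\ip\xi\lambda=3L+J+\frac12\|\xi\|^2$;
    \item[\textup{(b)}] $\ip\xi{\alpha+\beta}\leq4L+2J$;
    \item[\textup{(c)}] $(\xi,\lambda)\leq3N+\frac12Y+\frac12\|\xi\|^2$;
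    \item[\textup{(d)}] $\ip\xi{a^{(0)}+b^{(1)}}\leq L+K$.
    \end{enumerate}
  \end{lemma}

  \begin{lemma}\label{lem:n}
    $(\xi,n)\leq3N+\frac12Y+\|\xi\|\bigl(\frac94\sqrt L+3\sqrt
    J\bigr)$.
  \end{lemma}

  \begin{lemma}\label{lem:norm}
    $\|\xi\|\leq\frac32\sqrt L+\frac35\sqrt J$.
  \end{lemma}

  The lemmas are proved in the next subsection. Since $\cE$ is an
  orthogonal projection,
  \[
  \|\cE(\rho)\|^2=\|\gamma-\cE(\xi)\|^2\geq\|\gamma\|^2-\ip\xi{2\gamma}\enspace.
  \]
  Expand $2\gamma$ by Lemma~\ref{lem:model}, and bound the terms by
  Lemmas~\ref{lem:four} and~\ref{lem:n}. This gives
  \[
  \ip\xi{2\gamma}\leq\tfrac{17}2L+\tfrac72J+3N+\tfrac12Y+K
  +\tfrac7{12}\|\xi\|^2+\|\xi\|\bigl(\tfrac34\sqrt L+\sqrt J\bigr)\enspace.
  \]
  By Lemma~\ref{lem:norm}, the last two terms add up to at most
  $\frac{39}{16}L+3\sqrt{LJ}+\frac{81}{100}J$. When we subtract from
  $\|\gamma\|^2$, the terms in $N$, $Y$ and $K$ cancel, and
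  \[
  \|\cE(\rho)\|^2-R\geq\tfrac{17}{16}L-3\sqrt{LJ}+\tfrac{369}{100}J
  \geq\bigl(\sqrt L-\tfrac32\sqrt J\bigr)^2\geq0\enspace.
  \]
  \qed
\end{proof}

\subsection{Proofs of the Lemmas}

\begin{proof}[Lemma~\ref{lem:model}]
  By~\eqref{eq:inv}, $4\gamma=2(\alpha+\beta)+2(\alpha+\beta)'
  +2(\mu+\mu^{(0)}+\mu^{(1)}+\mu')$. With~\eqref{eq:mu}, this becomes
  \begin{equation}\label{eq:gamma}
    2\gamma=(2\alpha+2\beta+\mu)+(\alpha+\beta+\mu)'
    +\bigl(a^{(0)}+b^{(1)}\bigr)\enspace.
  \end{equation}
  The first claim follows, because
  $2\alpha+2\beta+\mu=\frac12\lambda+\frac32(\alpha+\beta)$ and
  $\alpha+\beta+\mu=\frac23\lambda+\frac13n$.

  For the second claim, we compute $2\|\gamma\|^2=\ip\lambda{2\gamma}$
  from the three groups of~\eqref{eq:gamma}, starting with the last.
  By~\eqref{eq:inv} and~\eqref{eq:mu},
  $\lambda^{(0)}=3\alpha+\beta'+2a^{(0)}$ and
  $\lambda^{(1)}=3\beta+\alpha'+2b^{(1)}$. Hence
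  \[
  \ip\lambda{a^{(0)}+b^{(1)}}=\ip{\lambda^{(0)}}a+\ip{\lambda^{(1)}}b
  =3L+N+2K\enspace.
  \]
  Next,
  $(\alpha,\beta)=\ip\alpha{\beta^{(0)}}=\ip{\alpha^{(0)}}\beta=\ip\alpha\beta$.
  Using~\eqref{eq:forms}, we get
  \begin{align*}
    (\lambda,\alpha+\beta+\mu)&=(4n+3h,3n+2h)
    =12(n,n)+17(n,h)+6(h,h)\\
    &=12(\alpha,\beta)+5(n,h)+6Y=12\ip\alpha\beta+5N+Y\enspace.
  \end{align*}
  Finally, $L=\ip\mu{\alpha+\beta}-\|\alpha\|^2-\|\beta\|^2$ and
  $J=\|\mu\|^2-\ip\mu{\alpha+\beta}+\ip\alpha\beta$, so
  \begin{align*}
    &\ip\lambda{2\alpha+2\beta+\mu}+12\ip\alpha\beta\\
    &\qquad=2\|\alpha\|^2+2\|\beta\|^2+2\|\mu\|^2+16\ip\alpha\beta
    +5\ip\mu{\alpha+\beta}\\
    &\qquad=2R+21L+16J\enspace.
  \end{align*}
  Altogether, $2\|\gamma\|^2=2R+24L+16J+6N+Y+2K$.\qed
\end{proof}

\begin{proof}[Lemma~\ref{lem:four}]
  (a) The trace of~\eqref{eq:sq} gives
  $\|\lambda\|^2-\|\rho\|^2=6L+2J$. The left side equals
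  $2\ip\xi\lambda-\|\xi\|^2$.

  (b) We adapt the argument of Powers and St{\o}rmer~\cite{PS70}. Let
  $w=4\alpha-\rho$. Let $Q$ project onto the eigenspaces of $w$ with
  positive eigenvalue, and put $w_+=Qw$. We have
  \[
  \tfrac12\{w,4\alpha+\rho\}=16\sigma_0-\Sigma
  =7(M-\sigma_1)-9(M-\sigma_0)\leq7(M-\sigma_1)\enspace.
  \]
  Take the inner product with $Q$. By~\eqref{eq:rho},
  $4\alpha+\rho\geq7\alpha$, and therefore
  \[
  7\ip w\alpha\leq7\ip{w_+}\alpha\leq\ip{w_+}{4\alpha+\rho}
  \leq7\ip Q{M-\sigma_1}\leq7\Tr(M-\sigma_1)\enspace.
  \]
  Thus $\ip w\alpha\leq\|\mu\|^2-\|\beta\|^2=\|b\|^2+2\ip b\beta$. Now
  $\xi=w+3a-b$. Also $\alpha=\beta+b-a$, so that $\ip b\alpha=\ip
  b\beta+\|b\|^2-J$. It follows that
  \[
  \ip\xi\alpha\leq3\ip a\alpha+\ip b\beta+J\enspace.
  \]
  By symmetry, $\ip\xi\beta\leq3\ip b\beta+\ip a\alpha+J$. Add the two
  bounds.

  (c) Apply Fact~\ref{fact:lieb} to $\Sigma=7\sigma_0+7\sigma_1+2M$
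  and $\Sigma'=7\sigma_1'+7\sigma_0'+2M'$, pairing the summands in the
  order written. This gives
  $(\rho,\rho)\geq14(\alpha,\beta)+2(\mu,\mu)$. Since $\lambda=4n+3h$
  and $\mu=n+h$, the identities~\eqref{eq:forms} give
  \[
  (\lambda,\lambda)-14(\alpha,\beta)-2(\mu,\mu)
  =6(n,h)+7(h,h)-14(a,b)=6N+Y\enspace.
  \]
  Hence $2(\xi,\lambda)=(\lambda,\lambda)-(\rho,\rho)+(\xi,\xi)\leq
  6N+Y+\|\xi\|^2$.

  (d) By~\eqref{eq:xi} and~\eqref{eq:mu},
  $\ip\xi{a^{(0)}}\leq\ip\mu{a^{(0)}}=\ip{\mu^{(0)}}a=\ip a\alpha+\ip
  a{a^{(0)}}$. The bound for $b^{(1)}$ is symmetric.\qed
\end{proof}

\begin{proof}[Lemma~\ref{lem:n}]
  We would like to use $\xi\leq\frac34h$, but $n$ is not PSD. We
  therefore approximate it by a PSD operator $\tilde n$. Put
  \[
  A=\mu^{-1/2}a\mu^{-1/2}\enspace,\qquad B=\mu^{-1/2}b\mu^{-1/2}\enspace,
  \qquad\nu=\one-A-B\enspace.
  \]
  Then $0\leq A,B\leq\one$, so $-\one\leq\nu\leq\one$, and
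  $n=\mu^{1/2}\nu\mu^{1/2}$. Let $G=(\one+\nu)/2$, so that $0\leq
  G\leq\one$, and define
  \[
  \tilde n=\mu^{1/2}\,\nu G\nu\,\mu^{1/2}\geq0\enspace.
  \]

  \emph{Upper bounds on $\tilde n$.} Write $\nu=C-A$ with $C=\one-B$.
  Expanding the inequality $(3C+A)G(3C+A)\geq0$ gives
  \[
  \nu G\nu\leq4\,CGC+\tfrac43AGA\enspace.
  \]
  Here $CGC\leq C^2\leq C$. Since $G\leq\one-A/2$, we also have
  $AGA\leq A^2-A^3/2\leq A/2$. Conjugating by $\mu^{1/2}$ gives the
  first of the following bounds, and the second is symmetric:
  \[
  \tilde n\leq4\beta+\tfrac23a\enspace,\qquad
  \tilde n\leq4\alpha+\tfrac23b\enspace.
  \]
  Pair the first with $a$ and the second with $b$. By~\eqref{eq:xi},
  \begin{equation}\label{eq:nt}
    (\xi,\tilde n)\leq\tfrac34\bigl((a,\tilde n)+(b,\tilde n)\bigr)
    \leq\tfrac34\bigl(4N+\tfrac23Y\bigr)=3N+\tfrac12Y\enspace.
  \end{equation}

  \emph{Distance from $n$.} We have $n-\tilde
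  n=\mu^{1/2}g(\nu)\mu^{1/2}$, where $g(s)=s(1-s)(1+s/2)$. For
  $s,s'\in[-1,1]$,
  \[
  g(s)g(s')\leq\tfrac94\,|(1-s)s'|\cdot|(1-s')s|
  \leq\tfrac98\bigl((1-s)^2s'^2+(1-s')^2s^2\bigr)\enspace.
  \]
  Work in an orthonormal eigenbasis of $\nu$, with eigenvalues
  $\nu_i$. Since $|\mu_{ij}|=|\mu_{ji}|$,
  \begin{align*}
    \|n-\tilde n\|^2&=\sum_{i,j}|\mu_{ij}|^2g(\nu_i)g(\nu_j)\\
    &\leq\tfrac94\sum_{i,j}|\mu_{ij}|^2(1-\nu_i)^2\nu_j^2
    =\tfrac94\,\|(\one-\nu)\mu\nu\|^2\enspace.
  \end{align*}
  Next,
  \[
  (\one-\nu)\mu\nu=A\mu(\one-A)+B\mu(\one-B)-A\mu B-B\mu A\enspace.
  \]
  If $0\leq S,T\leq\one$, then $\|S\mu T\|^2=\Tr(S^2\mu
  T^2\mu)\leq\Tr(S\mu T\mu)$. The four terms above thus have squared
  norms at most $\ip a\alpha$, $\ip b\beta$, $J$ and $J$. Therefore
  \[
  \|n-\tilde n\|\leq\tfrac32\bigl(\sqrt{2L}+2\sqrt J\bigr)
  \leq\tfrac94\sqrt L+3\sqrt J\enspace.
  \]
  The lemma follows from~\eqref{eq:nt} and $(\xi,n)\leq(\xi,\tilde
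  n)+\|\xi\|\,\|n-\tilde n\|$.\qed
\end{proof}

\begin{proof}[Lemma~\ref{lem:norm}]
  Put $S=(\lambda+\rho)/2$, so that $\{S,\xi\}=\lambda^2-\rho^2$. We
  have $\lambda=3\alpha+\beta+2a=3\beta+\alpha+2b$ and
  $\lambda\geq2\mu$. Together with~\eqref{eq:rho}, this gives
  \begin{equation}\label{eq:S}
    S\geq3\alpha+\tfrac43a\enspace,\qquad
    S\geq3\beta+\tfrac43b\enspace,\qquad S\geq\tfrac53\mu\enspace.
  \end{equation}
  In particular $S$ is positive definite, so there is a Hermitian $H$
  with $\{S,H\}=\xi$. By~\eqref{eq:sq},
  \begin{equation}\label{eq:xinorm}
    \|\xi\|^2=\ip H{\{S,\xi\}}
    =\ip H{\{a,b\}}+3\ip H{\{a,\alpha\}}+3\ip H{\{b,\beta\}}\enspace.
  \end{equation}

  For PSD $T,V$, put $\kappa(T,V)=\Tr(HTHV)$. This is symmetric,
  bilinear and nonnegative, and hence monotone in each argument. The
  Cauchy--Schwarz inequality gives
  \begin{equation}\label{eq:cs}
    \ip H{\{T,V\}}\leq2\,\|T^{1/2}V^{1/2}\|\cdot\|V^{1/2}HT^{1/2}\|
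    =2\sqrt{\ip TV\,\kappa(T,V)}\enspace.
  \end{equation}
  Moreover, $\|\xi\|^2=\|SH-HS\|^2+4\kappa(S,S)\geq4\kappa(S,S)$.
  By~\eqref{eq:S} and $\mu\geq a,b$, the number $\kappa(S,S)$ is at
  least each of $8\kappa(a,\alpha)$, $8\kappa(b,\beta)$ and
  $\frac{25}9\kappa(a,b)$. Thus
  \[
  \kappa(a,\alpha)\leq\tfrac1{32}\|\xi\|^2\enspace,\qquad
  \kappa(b,\beta)\leq\tfrac1{32}\|\xi\|^2\enspace,\qquad
  \kappa(a,b)\leq\tfrac9{100}\|\xi\|^2\enspace.
  \]
  Substituting these bounds and~\eqref{eq:cs} into~\eqref{eq:xinorm},
  we obtain
  \[
  \|\xi\|\leq\tfrac35\sqrt J+\tfrac6{\sqrt{32}}
  \Bigl(\sqrt{\ip a\alpha}+\sqrt{\ip b\beta}\Bigr)
  \leq\tfrac35\sqrt J+\tfrac32\sqrt L\enspace.
  \]
  \qed
\end{proof}

\section{Kitaev's Duality for Guessing}\label{app:dual}

The argument is that of~\cite{Kit03,ABDR04}, with a different last
step.

\begin{proof}[Lemma~\ref{lem:dual}]
  Consider the following semidefinite program. The variables are
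  Hermitian operators $\varrho_0,\dots,\varrho_m$ on $\cA$, a PSD
  operator $\tau_j$ on $\cA\otimes\cM$ for each step $j$ of Alice, and
  four PSD operators $\omega_x$ on $\cA$. We maximize
  $\sum_x\Tr(\Pi_x\omega_x)$ subject to
  \begin{align*}
    &\varrho_0=\kb0\enspace,\qquad\textstyle\sum_x\omega_x=\varrho_m\enspace,\\
    &\Tr_\cM\tau_j=\varrho_{j-1}\enspace,\quad
    \varrho_j=\Tr_\cM(U_j\tau_jU_j^\dagger)&&\text{at the steps of Alice,}\\
    &\varrho_j=\varrho_{j-1}&&\text{at the steps of Bob.}
  \end{align*}
  Every feasible point is realized by a cheating Bob who keeps a
  purification of $\cA$. By acting on it, he can prepare any extension
  $\tau_j$ of $\varrho_{j-1}$ as the state of $\cA\otimes\cM$. At the
  end, he can measure it so that his guess $x$ leaves $\cA$ in the
  unnormalized state $\omega_x$. The value of the program is therefore
  at most $P_B$.

  The dual program minimizes $\bra0Z_0\ket0$ over Hermitian operators
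  $Z_j$ that satisfy properties~2 and~3 of the lemma. The primal is
  feasible. The dual is strictly feasible, as one sees by taking
  multiples of the identity that exceed $1$ and decrease at each step
  of Alice. Hence the two values are equal, and a nearly optimal dual
  solution has property~1. All the $Z_j$ are PSD, by backward
  induction from $Z_m\geq\Pi_x$.

  The operators $\tilde Z_j$ are obtained by exchanging the parties
  and replacing the four projectors $\Pi_x$ by the two projectors
  $\Gamma_{c,0}+\Gamma_{c,1}$.\qed
\end{proof}

\end{document}
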